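\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}
\newtheorem{problem}{Open Problem}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\ar}{\mathcal{A}_r}
\newcommand{\ve}{\varepsilon}

\title{Radicals of Finitely Generated Noetherian Rings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Over every countable field we construct a two-generated algebra which is a left and right Noetherian domain with nonzero Jacobson radical. Hence the Nullstellensatz holds for all finitely generated Noetherian algebras over a field if and only if the field is uncountable. More generally, every countable commutative Noetherian local ring is a central subring of a two-generated Noetherian ring whose radical is generated by the maximal ideal of the given ring. The growth rate of these examples can be made arbitrarily close to that of the free algebra. We also construct finitely generated Noetherian domains of infinite Krull dimension, and residually finite Noetherian modules of maximal growth.

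\medskip\noindent
\emph{Key words:} Noetherian ring, Jacobson radical, Nullstellensatz, Krull dimension, free ideal ring, growth.

\noindent\emph{MSC:} 16P40, 16N20, 16P60, 16P90.
\end{abstract}

\tableofcontents

\section*{Introduction}\addcontentsline{toc}{section}{Introduction}

Suppose that an algebra $A$ over a field $\Phi$ is generated by finitely many elements. If they commute, then two theorems of Hilbert apply. By the Basis Theorem, $A$ is Noetherian. By the Nullstellensatz, an element which annihilates all simple $A$-modules is nilpotent; in other words, the Jacobson radical $J(A)$ is nil. Without commutativity both statements may fail, and one would like to know whether the second of them still follows from the first. Nil ideals of Noetherian rings are nilpotent, so the question takes the following form: \emph{is the Jacobson radical of a finitely generated Noetherian algebra nilpotent?} It is usually attributed to L.~W.~Small. For the background, see \cite[Chapter 9]{MR} and the surveys \cite{Sm,Be2}.

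If $\Phi$ is uncountable, the answer is positive by a theorem of Amitsur \cite{Am}. Over any field, it is positive for algebras with a polynomial identity \cite{Br}, for enveloping algebras of finite-dimensional Lie algebras and group algebras of polycyclic groups \cite[Chapter 9]{MR}, and for algebras with a finite-dimensional filtration whose associated graded algebra is Noetherian \cite{ASZ}. If the chain condition is dropped, then finitely generated algebras with non-nil radical exist over all countable fields, as shown by Beidar \cite{Bei}. Finitely presented examples were recently given by Gubarev \cite{Gu}.

Our point of departure is the paper of Bahturin and Olshanskii \cite{BO}. They showed that a module over the free associative algebra $\ar$ of rank $r>1$ may grow as fast as a free module and still satisfy strong finiteness conditions, and they asked about the maximum condition. Their modules are obtained by imposing relations one at a time, so sparsely that there is always room for one more. Here we pursue the same plan for rings, where the relations are two-sided. Graded methods cannot produce large Noetherian algebras, since by \cite{SZ} a connected graded Noetherian algebra has subexponential growth.

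Our main result, Theorem \ref{tMain}, answers Small's question in the negative. It says that \emph{every countable commutative Noetherian local ring $C$, with maximal ideal $\m$, is a central subring of a two-generated left and right Noetherian ring $A$ such that $J(A)=\m A$.} If $C$ is regular, then $A$ is a domain. The choice $C=\Phi[h]_{(h)}$ gives a counterexample over any countable field, so the restriction on the field in Amitsur's theorem is exactly the right one (Corollary \ref{cNull}). As a by-product, we answer a question of Bell \cite{Be1} on extensions of the base field (Corollary \ref{cBell}).

For any $\ve>0$, our algebras can be chosen with $r$ generators and with growth at least $(r-\ve)^n$. One cannot do better: by \cite[Subsection 2.2]{BO}, every proper quotient algebra of $\ar$ grows exponentially slower than $r^n$.

The proof has two parts. In Section \ref{sPID} we construct the quotient ring $R=A/J(A)$. It is a finitely generated skew Laurent polynomial ring over a division ring. It has infinitely many defining relations $f_0,f_1,\ldots$, and they are independent in a strong sense. In Section \ref{sRad} we deduce that the relations $f_n=0$ can be replaced by $f_n=b_n$, with arbitrary $\m$-adic series $b_n$ without constant term, and the ring does not collapse. Each $b_n$ is then equal to a \emph{polynomial} in the generators. It remains to arrange that the $b_n$ account for the results of all long divisions which occur in the usual proof that a complete ring is Noetherian. These divisions depend on the $b_n$. However, a finite part of a division uses only finitely many relations, and this allows us to break the circle.

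Several ingredients come from earlier work. Resco and Small \cite{RS} noticed that a skew polynomial ring can be a finitely generated algebra although its coefficient field is not finitely generated; see also \cite{Gr}. Their algebras, which have zero radical, are the closest predecessors of ours. The division ring in Section \ref{sPID} is built with Cohn's version \cite{Co} of the amalgamation technique of Higman, Neumann and Neumann. The idea of making an element invertible by equating it with a complicated group word appears in the work of Atkarskaya, Kanel-Belov, Plotkin and Rips \cite{AKPR}. Lifting relations order by order is a standard method of deformation theory \cite{Ge}.

A third classical property of finitely generated commutative algebras is the finiteness of the Krull dimension. In Section \ref{sKrull} we show, by a different and shorter argument, that it does not follow from the chain condition either. By Theorem \ref{tCenter}, every countable commutative Noetherian ring has a faithfully flat extension which is the center of a finitely generated Noetherian ring with the same lattice of ideals. This gives finitely generated Noetherian domains of infinite Krull dimension over all countable fields. We know of no earlier examples of this kind. Finally, in Section \ref{sMod} we answer the question of \cite{BO} about Noetherian modules.

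All rings are associative with $1$. ``Noetherian'' means left and right Noetherian, and finite sets are regarded as countable.

\section{Free families in division rings}\label{sFree}

In this section all rings are algebras over a fixed field $k$.

\subsection{Free ideal rings}

An $n\times n$ matrix is \emph{full} if it is not a product of an $n\times(n-1)$ matrix and an $(n-1)\times n$ matrix. Clearly, a matrix is full if its image under some homomorphism to a division ring is invertible. We need the following facts about free ideal rings, or \emph{firs}.

\begin{enumerate}
\item[(F1)] A fir $\Lambda$ embeds in a division ring $U(\Lambda)$, generated by $\Lambda$, over which all full matrices over $\Lambda$ are invertible. Any ring homomorphism from $\Lambda$ which inverts all full matrices extends to $U(\Lambda)$ \cite[Section 4.5]{Co}.
\item[(F2)] The coproduct $\Lambda*_B\Lambda'$ of two firs over a common division subring $B$ is a fir containing both factors. Division rings and group algebras of free groups are firs \cite[Section 5.3]{Co}.
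\item[(F3)] If $H$ is a subgroup of a free group $F$, then full matrices over $kH$ remain full over $kF$. This follows from Lewin's theorem \cite{Le} that, for any ordering of the group $F$, the division ring generated by $kF$ in the ring of Mal'cev--Neumann series is $U(kF)$. One applies this theorem to $H$ with the induced ordering.
\end{enumerate}

The next remark is immediate from (F1).

\begin{enumerate}
\item[($\dagger$)] \emph{Let $\varphi:\Lambda\to\Lambda'$ be a homomorphism of firs. Suppose that its composition with some homomorphism from $\Lambda'$ to a division ring inverts all full matrices. Then $\varphi$ takes full matrices to full matrices and extends to an embedding $U(\Lambda)\to U(\Lambda')$.}
\end{enumerate}

Note also that two ring homomorphisms defined on a division ring coincide if they agree on a set which generates it as a division ring.

\subsection{Free families}

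Let $B\subset P$ be division rings and $Z$ a family of nonzero elements of $P$. We write $B(Z)$ for the division subring generated by $B$ and $Z$. We write $B\{Z\}$ for the fir $B*_k kF(Z)$, where $F(Z)$ is the free group on the index set of $Z$.

\begin{definition}
The family $Z$ is \emph{free over $B$} if the natural homomorphism $B\{Z\}\to P$ inverts all full matrices.
\end{definition}

In this case $B(Z)$ is naturally isomorphic to $U(B\{Z\})$.

\begin{lemma}\label{lFree}
The following are true.
\begin{enumerate}
\item[\rm(a)] If $Z=Z_1\sqcup Z_2$ is free over $B$, then $Z_1$ is free over $B$ and $Z_2$ is free over $B(Z_1)$.
\item[\rm(b)] If an element $z$ is free over $B$ and $0\ne a\in B$, then $za$ is free over $B$.
\item[\rm(c)] Let $B$ be a common division subring of division rings $P$ and $Q$. If a family $Z$ in $Q$ is free over $B$, then in $U(P*_BQ)$ it is free over $P$.
\end{enumerate}
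\end{lemma}

\begin{proof}
(a) The ring $B\{Z_1\}$ is a retract of $B\{Z\}$, so full matrices over it remain full over $B\{Z\}$. This proves the first claim. Set $B_1=B(Z_1)$. By ($\dagger$), the map $B\{Z\}\to B_1\{Z_2\}$ extends to an embedding $U(B\{Z\})\to U(B_1\{Z_2\})$. It is onto because its image contains $B$, $Z_1$ and $Z_2$. The inverse isomorphism $U(B_1\{Z_2\})\to B(Z)$ extends the natural map of $B_1\{Z_2\}$, which therefore inverts all full matrices.

(b) The ring $B\{z\}$ has an automorphism which is identical on $B$ and sends $z$ to $za$.

(c) Apply ($\dagger$) to $B\{Z\}\to P\{Z\}\to U(P*_BQ)$. We see that $B(Z)$ embeds in $W=U(P\{Z\})$. Hence there is a natural homomorphism $P*_BQ\to U(W*_{B(Z)}Q)$. Its composition with $P\{Z\}\to P*_BQ$ is the embedding of $P\{Z\}$ in $W$. Now the claim follows by another application of ($\dagger$).
\end{proof}

\section{A principal ideal domain with independent relations}\label{sPID}

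In this section and the next one, $C$ is a countable commutative Noetherian local ring with maximal ideal $\m$ and residue field $k$.

\subsection{Notation}\label{ssNot}

Let $F$ be the free group with basis $x_1,\ldots,x_r$, $r>1$, and let $S=CF$ be its group ring. Set
\[
t=x_1,\qquad y=x_1x_2,\qquad Y=\{y,x_3,\ldots,x_r\}.
\]
Then $\{t\}\cup Y$ is another basis of $F$. The \emph{degree} of an element of $F$ is the exponent sum of $t$ with respect to this basis. Let $\sigma$ be the automorphism $s\mapsto tst^{-1}$ of $S$, and put $Y_i=\sigma^i(Y)$, $y_i=\sigma^i(y)$. The subgroup $N$ of elements of degree zero is freely generated by all $Y_i$, $i\in\mathbb{Z}$. We fix an integer $L\ge2$ and set
\[
N_n=\langle Y_0,Y_1,\ldots,Y_{L+n}\rangle,\qquad n\ge-1.
\]
We will use two sequences of elements of $N_0\cap\langle x_1,x_2\rangle$:
\begin{align*}
w_0&=y_L^2, & w_j&=y_L\,(y_0^{j}y_1y_0^{-j})\,y_L^{-1}\quad(j\ge1),\\
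u_0&=y_0^{-2}, & u_j&=y_0\,(y_1^{j}y_2y_1^{-j})\,y_0^{-1}\quad(j\ge1).
\end{align*}
The group $N_0=N_{-1}*\langle y_L\rangle$ contains the subgroup $N_{-1}*y_LN_{-1}y_L^{-1}*\langle y_L^2\rangle$ of index $2$. Hence $Y_0,\ldots,Y_{L-1}$ and all $w_j$ together form a basis of a subgroup of $N_0$. For the same reason, so do $Y_1,\ldots,Y_L$ and all $u_j$.

\subsection{A chain of division rings}\label{ssChain}

We construct division $k$-algebras $P_{-1}\subset P_0\subset P_1\subset\cdots$. At stage $n\ge0$ we will have a homomorphism of $C$-algebras $\pi:CN_n\to P_n$ such that $P_n$ and $P_{n-1}$ are generated as division $k$-algebras by $\pi(N_n)$ and $\pi(N_{n-1})$. We will also have an embedding $\sigma:P_{n-1}\to P_n$ with $\sigma\pi=\pi\sigma$ on $CN_{n-1}$. These data will satisfy two conditions:
\begin{enumerate}
\item[(A$_n$)] the family $\pi\sigma^n(w_j)$, $j\ge n$, is free over $P_{n-1}$;
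\item[(B$_n$)] the family $\pi(u_j)$, $j\ge n$, is free over $\sigma(P_{n-1})$.
\end{enumerate}

We start with $P_0=U(kN_0)$. By (F3), a basis of any subgroup of $N_0$ is free over $k$ in $P_0$. This gives the embedding $\sigma:P_{-1}\to P_0$. Together with Lemma \ref{lFree}(a), it also gives (A$_0$) and (B$_0$).

Suppose that stage $n$ has been reached. We choose an element $a_n\in CN_{n-1}$ with $\pi(a_n)\ne0$, by a rule given below, and set
\begin{equation}\label{eRel}
v_n=\sigma^n(w_n)\,a_n\in CN_n,\qquad f_n=\sigma(v_n)-u_n\in CN_{n+1}.
\end{equation}
By Lemma \ref{lFree}(a),(b), the element $\pi(v_n)$ is free over $P_{n-1}$, and $\pi(u_n)$ is free over $\sigma(P_{n-1})$. Hence $\sigma$ extends to an isomorphism between the division subrings
\[
B_n=P_{n-1}\bigl(\pi(v_n)\bigr)\quad\text{and}\quad B_n'=\sigma(P_{n-1})\bigl(\pi(u_n)\bigr)
\]
of $P_n$ which sends $\pi(v_n)$ to $\pi(u_n)$. We extend it further to an isomorphism of $P_n$ onto a new copy $\sigma(P_n)\supset B_n'$, and define
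\[
P_{n+1}=U\bigl(P_n*_{B_n'}\sigma(P_n)\bigr).
\]
The map $\pi$ is defined on $Y_{L+n+1}$ by the rule $\pi\sigma=\sigma\pi$. Then $\pi(f_n)=0$.

By Lemma \ref{lFree}(a), the family $\pi\sigma^n(w_j)$, $j>n$, is free over $B_n$. So its image in $\sigma(P_n)$ is free over $B_n'$, and by Lemma \ref{lFree}(c) this image is free over $P_n$. This is (A$_{n+1}$). Similarly, the family $\pi(u_j)$, $j>n$, in $P_n$ is free over $B_n'$, hence over $\sigma(P_n)$. This is (B$_{n+1}$).

The elements $a_n$ are chosen as follows. We put $a_0=y_{L-1}\cdots y_1y_0$, and $a_n=1$ for odd $n$. We fix in advance a list, indexed by the positive even integers, in which every element of the countable ring $\bigcup_n CN_n$ occurs infinitely often. For even $n>0$ we take for $a_n$ the entry with index $n$, provided that it lies in $CN_{n-1}$ and has nonzero image under $\pi$. Otherwise we put $a_n=1$.

Now $\sigma$ is an endomorphism of the division ring $P=\bigcup_nP_n$. Let $E$ be the direct limit of $P\xrightarrow{\sigma}P\xrightarrow{\sigma}\cdots$. It is a countable division ring containing $P$, and $\sigma$ extends to an automorphism of $E$. We define
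\[
R=E[t,t^{-1};\sigma],\qquad te=\sigma(e)t\ \text{ for }e\in E.
\]
The map $\pi$ extends to $CN$ by the rule $\pi\sigma=\sigma\pi$, and then to a homomorphism $\pi:S\to R$ with $\pi(t)=t$. Our choice of the $a_n$ has the following consequence.

\begin{enumerate}
\item[($*$)] \emph{If $a\in CN$ and $\pi(a)\ne0$, then $\sigma^i(a)=a_n$ for some $i$ and some even $n$. Modulo this $f_n$, the element $a$ is equal to an element of the group $\langle x_1,x_2\rangle$.}
\end{enumerate}

\begin{lemma}\label{lSimple}
The ring $R$ is a simple principal left and right ideal domain.
\end{lemma}

\begin{proof}
A skew Laurent polynomial ring over a division ring is always a principal ideal domain. It is simple if no positive power of $\sigma$ is inner \cite[Chapter 1]{MR}. Suppose that $\sigma^d$, $d>0$, is the conjugation by $e\in E$. Then it is also the conjugation by $\sigma^i(e)$ for any $i$, so we may assume that $e\in P_n$, where $n\ge d$. It follows that $\sigma^d(P_n)\subset P_n$. Hence $\pi(Y_{L+n+1})\subset P_n$ and $P_{n+1}=P_n$, contrary to (A$_{n+1}$).
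\end{proof}

\subsection{Defining relations}

Let $\mathfrak f$ be the ideal of $S$ generated by $f_0,f_1,\ldots$

\begin{proposition}\label{pPres}
The map $\pi:S\to R$ is surjective, and its kernel is $\mathfrak f+\m S$.
\end{proposition}

\begin{proof}
Let $\Lambda$ be the quotient of $CN$ by the ideal generated by $\m$ and all $\sigma^i(f_n)$, $i\in\mathbb Z$, $n\ge 0$. Then $\sigma$ acts on $\Lambda$, and $S/(\mathfrak f+\m S)=\Lambda[t,t^{-1};\sigma]$. So it is enough to show that the induced map $\bar\pi:\Lambda\to E$ is bijective.

By (\ref{eRel}), every $a_n$ is invertible in $\Lambda$. By ($*$), so is every element outside $\ker\bar\pi$. Thus $\Lambda$ is a local ring with radical $\ker\bar\pi$. The image of $\bar\pi$ is a division ring containing $k$ and $\pi(N)$, so it equals $E$. In particular, a square matrix over $\Lambda$ is invertible as soon as its image over $E$ is invertible.

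We now construct homomorphisms of $k$-algebras $\theta_n:P_n\to\Lambda$ such that $\theta_n\pi$ is the natural map $CN_n\to\Lambda$. For such $\theta_n$, the map $\bar\pi\theta_n$ is identical on $P_n$, since it is identical on the generators. A full matrix over $kN_0$ is invertible over $E$, hence over $\Lambda$. So $\theta_0$ exists by (F1).

Given $\theta_n$, consider $\theta'=\sigma\theta_n\sigma^{-1}:\sigma(P_n)\to\Lambda$. The maps $\theta_n$ and $\theta'$ agree on $\pi\sigma(N_{n-1})$. They also agree on the element $\pi(u_n)=\pi\sigma(v_n)$, because $f_n=0$ in $\Lambda$. Therefore they agree on $B_n'$ and define a homomorphism $P_n*_{B_n'}\sigma(P_n)\to\Lambda$. Its composition with $\bar\pi$ is the embedding in $P_{n+1}$. Hence it inverts all full matrices, and by (F1) it extends to the required map $\theta_{n+1}$.

Thus $\bar\pi$ is injective on the image of each $CN_n$. Applying powers of $\sigma$, we conclude that it is injective on $\Lambda$.
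\end{proof}

\subsection{Independence of the relations}

Let $M=\End_k(R)$. We regard $R$ as the subring of left multiplications in $M$, so that $M$ is an $S$-bimodule via $\pi$. Since $F$ is free, for every $z\in M$ there is a unique $C$-linear derivation $\partial_z:S\to M$ with
\[
\partial_z(t)=tz,\qquad \partial_z(Y)=0.
\]
It depends linearly on $z$, and for all $s\in S$ we have
\begin{equation}\label{eDer}
\partial_z(\sigma(s))=t\bigl(\partial_z(s)+[z,\pi(s)]\bigr)t^{-1}.
\end{equation}

\begin{lemma}\label{lInner}
For any sequence $c_0,c_1,\ldots$ in $M$ there are $z_0,z_1,\ldots\in M$ such that
\begin{enumerate}
\item[\rm(a)] $z_n$ depends only on $n$ and $c_n$, commutes with $P_{n-1}$, and satisfies $[z_n,\pi(v_n)]=c_n$;
\item[\rm(b)] for every $\xi\in R$ we have $z_n(\xi)=0$ for all sufficiently large $n$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $v=\pi(v_n)$. Consider the homomorphism $P_{n-1}\{v\}\to M[\epsilon]/(\epsilon^2)$ which is identical on $P_{n-1}$ and sends $v$ to $v+\epsilon c_n$. Since $v$ is free over $P_{n-1}$, it inverts all full matrices modulo $\epsilon$, and hence it inverts them. By (F1) it extends to a homomorphism $b\mapsto b+\epsilon\delta(b)$ defined on $B_n$. Here $\delta:B_n\to M$ is a derivation with $\delta(P_{n-1})=0$ and $\delta(v)=c_n$.

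Fix an enumeration $\xi_1,\xi_2,\ldots$ of $R$, the same for all $n$. Let $\Xi_n$ consist of those $\xi_i$ which are not left $B_n$-linear combinations of the preceding ones. This is a left basis of $R$ over $B_n$. Define $z_n\in M$ by $z_n(b\xi)=\delta(b)(\xi)$ for $b\in B_n$ and $\xi\in\Xi_n$. For $b'\in B_n$ we get
\[
[z_n,b'](b\xi)=\delta(b'b)(\xi)-b'\delta(b)(\xi)=\delta(b')(b\xi).
\]
So $[z_n,b']=\delta(b')$, which proves (a).

Now fix $i$. The rank of the system $\xi_1,\ldots,\xi_i$ over $P_n$ is a non-increasing function of $n$. Since $P_{n-1}\subset B_n\subset P_n$, for large $n$ its ranks over $P_{n-1}$ and over $B_n$ are equal. For such $n$, the elements of $\Xi_n$ among $\xi_1,\ldots,\xi_i$ form a maximal $P_{n-1}$-independent subsystem. So $\xi_i$ is their linear combination with coefficients in $P_{n-1}$, and $z_n(\xi_i)=0$.
\end{proof}

\begin{proposition}\label{pIndep}
For any sequence $d_0,d_1,\ldots$ in $M$ there is $z\in M$ such that $\partial_z(f_n)=d_n$ for all $n$.
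\end{proposition}

\begin{proof}
Suppose that an element $z'\in M$ commutes with $P_{n-1}$. By (\ref{eDer}) and induction on $i$, we have $\partial_{z'}(Y_i)=0$ for $0\le i\le L+n$. So $\partial_{z'}$ vanishes on $CN_n$. Then (\ref{eRel}) and (\ref{eDer}) give
\begin{equation}\label{eTri}
\partial_{z'}(f_j)=0\quad(j<n),\qquad \partial_{z'}(f_n)=t\,[z',\pi(v_n)]\,t^{-1}.
\end{equation}
Using Lemma \ref{lInner}, choose $z_0,z_1,\ldots$ one after another, with
\[
c_n=t^{-1}\bigl(d_n-\partial_{z_0+\cdots+z_{n-1}}(f_n)\bigr)t.
\]
Then $\partial_{z_0+\cdots+z_n}(f_n)=d_n$. By Claim (b) of the lemma, $z=\sum_jz_j$ is a well-defined linear operator on $R$. The operator $\sum_{j>n}z_j$ commutes with $P_n$, so by (\ref{eTri}) its derivation annihilates $f_n$. Hence $\partial_z(f_n)=d_n$.
\end{proof}

\subsection{Growth}

Let $g(n)$ be the dimension of the $k$-subspace of $R$ spanned by the images of all monomials of length at most $n$ in $x_1,\ldots,x_r$.

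\begin{lemma}\label{lGrowth}
For any $\ve\in(0,1)$ the number $L$ can be chosen so that $g(n)\ge(r-\ve)^n$ for all sufficiently large $n$.
\end{lemma}

\begin{proof}
Choose $m$ with $r^m/(2m+1)>(r-\ve)^m$ and set $L=4m$. Call a monomial $w$ \emph{bounded} if the degrees of all its prefixes lie between $-2m$ and $2m$. In this case $t^{2m}w\in N_0t^j$ for some $j$. Since $kN_0$ embeds in $E$, the images of the bounded monomials are linearly independent in $R$.

At least $r^m/(2m+1)$ monomials of length $m$ have the same degree $d$, where $|d|\le m$. Interchanging $x_1$ and $x_2$, we get equally many of degree $-d$. A product in which blocks of these two kinds alternate is bounded. Thus $g(n)\ge\bigl(r^m/(2m+1)\bigr)^{\lfloor n/m\rfloor}$, and the claim follows.
\end{proof}

\section{Noetherian rings with non-nilpotent radical}\label{sRad}

\subsection{Adding tails to the relations}

Fix a $k$-basis of $R$. Let $V_j$ be the free $C/\m^j$-module on this basis, and let $M_j=\End_C(V_j)$, so that $M_1=M$. The reduction map $M_{j+1}\to M_j$ is onto. Since $\m^j/\m^{j+1}$ is finite-dimensional, the kernel of this map is $(\m^j/\m^{j+1})\otimes_kM$. We set
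\[
\cM=\varprojlim M_j,\qquad \cI_0=\cM,\qquad \cI_j=\ker(\cM\to M_j).
\]
Then $\cM$ is a complete filtered $C$-algebra with $\bigcap_j\cI_j=0$ and $\m^j\cM\subset\cI_j$. Its associated graded ring is $\gr C\otimes_kM$, where $\gr C=\bigoplus_j\m^j/\m^{j+1}$. The \emph{leading form} of an element of $\cI_j\setminus\cI_{j+1}$ is its class in $\cI_j/\cI_{j+1}$.

An element of $\cM$ is invertible if its image in $M$ is invertible. Let us fix preimages in $\cM$ of the elements of $\pi(Y)$. Then every preimage $T$ of $t$ defines a homomorphism of $C$-algebras $\rho_T:S\to\cM$ which lifts $\pi$.

\begin{definition}
A \emph{tail} is a formal series $b=b(1)+b(2)+\cdots$ with $b(l)\in\m^lS$. We write $\rho_T(b)$ for the convergent sum $\sum_l\rho_T(b(l))$.
\end{definition}

\begin{proposition}\label{pLift}
For arbitrary tails $b_0,b_1,\ldots$ there is $T$ such that $\rho_T(f_n)=\rho_T(b_n)$ for all $n$.
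\end{proposition}

\begin{proof}
Modulo $\cI_1$ the equations hold for any $T$. Suppose that for some $T$ they hold modulo $\cI_j$, where $j\ge1$. Fix a basis $\{\gamma_\mu\}$ of $\m^j/\m^{j+1}$, and write the class of $\rho_T(b_n)-\rho_T(f_n)$ in $\cI_j/\cI_{j+1}$ as $\sum_\mu\gamma_\mu\otimes d_{n,\mu}$. By Proposition \ref{pIndep} there are $z_\mu\in M$ with $\partial_{z_\mu}(f_n)=d_{n,\mu}$ for all $n$. Choose $\zeta\in\cI_j$ with class $\sum_\mu\gamma_\mu\otimes z_\mu$ and set $T'=T(1+\zeta)$.

Since $\cI_j^2\subset\cI_{j+1}$, the difference $\rho_{T'}-\rho_T$ induces a derivation $S\to\cI_j/\cI_{j+1}$. Its values on $t$ and $Y$ show that it equals $\sum_\mu\gamma_\mu\otimes\partial_{z_\mu}$. It vanishes on $\m S$, so $\rho_{T'}(b_n)\equiv\rho_T(b_n)$ modulo $\cI_{j+1}$. Therefore all the equations hold for $T'$ modulo $\cI_{j+1}$. Repeating this step, we obtain a convergent sequence whose limit is a solution.
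\end{proof}

\subsection{Choice of the tails}

Consider the graded subring
\[
G=\gr C\otimes_kR=\bigoplus_jG_j
\]
of $\gr\cM$. It is a quotient of a polynomial ring over $R$ in finitely many central variables, so it is Noetherian.

For $s\in\m^jS=\m^j\otimes_CS$ we denote by $[s]_j$ the image of $s$ in $G_j=\m^j\otimes_CR$. For any $T$, this is the class of $\rho_T(s)$ in $\cI_j/\cI_{j+1}$. By Proposition \ref{pPres},
\begin{equation}\label{eKer}
\text{the map }s\mapsto[s]_j\text{ is onto }G_j,\text{ with kernel }\m^j\mathfrak f+\m^{j+1}S.
\end{equation}

A \emph{division problem} consists of an element $s\in S$, integers $e_1,\ldots,e_m\ge0$, elements $s_i\in\m^{e_i}S$ for $i=1,\ldots,m$, and a side, right or left. There are countably many such problems.

\begin{proposition}\label{pTails}
One can choose tails $b_n$, with $b_n=0$ for all even $n$, which have the following property. Let $\rho=\rho_T$ be given by Proposition \ref{pLift}, and let $A=\rho(S)$. Then for every right division problem one of two possibilities holds:
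\begin{enumerate}
\item[\rm(1)] $\rho(s)\in\sum_i\rho(s_i)A$;
\item[\rm(2)] the coset $\rho(s)+\sum_i\rho(s_i)A$ contains a nonzero element whose leading form lies in $G$ but not in $\sum_i[s_i]_{e_i}G$.
\end{enumerate}
The symmetric statement holds for every left division problem.
\end{proposition}

\begin{proof}
We write the formulas for right problems. For left problems, the products $s_iq_i(l)$ below are replaced by $q_i(l)s_i$.

\medskip
\emph{1. Long division.} Suppose for the moment that the tails are known. We treat a problem by a sequence of moves with numbers $j=0,1,\ldots$, starting from $c_0=s$. Before move $j$ we have an element $c_j\in\m^jS$. For every $j'<j$ we also have a finite list $\Gamma_{j'}$ of triples $(p,n,p')$, where $p\in\m^{j'}S$, $p'\in S$ and $n\ge0$. At move $j$ we compute
\begin{equation}\label{eD}
d_j=c_j+\sum_{j'<j}\ \sum_{(p,n,p')\in\Gamma_{j'}}p\,b_n(j-j')\,p'\ \in\ \m^jS.
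\end{equation}
If $[d_j]_j\notin\sum_i[s_i]_{e_i}G$, the division \emph{stops}. Otherwise, by (\ref{eKer}), we can choose a decomposition
\begin{equation}\label{eMove}
d_j=\sum_{i:\,e_i\le j}s_i\,q_i(j-e_i)+\sum_{(p,n,p')\in\Gamma_j}p\,f_n\,p'+c_{j+1},
\end{equation}
where $q_i(l)\in\m^lS$, $c_{j+1}\in\m^{j+1}S$, and $p\in\m^jS$ for all triples in the finite list $\Gamma_j$. If the division stops, all $q_i(l)$ not yet defined are set equal to $0$.

\medskip
\emph{2. The schedule.} We now define the tails and carry out all the divisions simultaneously. Number the problems by $\tau=0,1,2,\ldots$ At the start, every even index $n$ is \emph{occupied} and has tail $b_n=0$, while all odd indices are \emph{vacant}. At step $\nu=0,1,2,\ldots$ we do three things, in this order.
\begin{enumerate}
\item[(i)] For every $\tau\le\nu$ whose division has not stopped, we make its move $j=\nu-\tau$.
\item[(ii)] Every vacant index which occurs in the lists $\Gamma_j$ just chosen becomes occupied and receives the zero tail.
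\item[(iii)] For every problem $\tau$ and every $i$ such that $\nu=\tau+e_i+1$, we occupy a new vacant index $n=n(\tau,i)$. We declare that $b_n(l)=q_i(l)$ for all $l\ge1$, where $q_i(l)$ refers to problem $\tau$.
\end{enumerate}
Each step occupies finitely many indices, so vacant ones are always available.

We have to check that the terms of the tails used in (\ref{eD}) are known when they are needed. The element $q_i(l)$ is known by the end of step $\tau+e_i+l$. Hence the following holds, for zero tails and for the tails in (iii) alike:
\begin{quote}
if $n$ is occupied by the end of step $\nu$, then $b_n(l)$ is known by the end of step $\nu+l-1$.
\end{quote}
An index $n$ which occurs in the list $\Gamma_{j'}$ of problem $\tau$ is occupied by the end of step $\tau+j'$. So $b_n(j-j')$ is known by the end of step $\tau+j-1$, whereas move $j$ is made at step $\tau+j$. Thus the recursion is well defined. Indices which remain vacant forever receive the zero tail. Only now do we apply Proposition \ref{pLift} and obtain $\rho$.

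\medskip
\emph{3. The result of a division.} Fix a problem, and suppose that its division has not stopped before move $j$. Adding up (\ref{eD}) for the moves up to $j$ and (\ref{eMove}) for the moves before $j$, we get the identity
\[
s=d_j+\sum_is_i\sum_{0\le l<j-e_i}q_i(l)+\sum_{j'<j}\ \sum_{(p,n,p')\in\Gamma_{j'}}p\Bigl(f_n-\sum_{l=1}^{j-j'}b_n(l)\Bigr)p'.
\]
Since $\rho(f_n)=\rho(b_n)$, the expression in brackets is mapped by $\rho$ into $\cI_{j-j'+1}$. Also $\rho(p)\in\cI_{j'}$. Therefore
\begin{equation}\label{eCong}
\rho(s)-\sum_i\rho(s_i)\sum_{0\le l<j-e_i}\rho(q_i(l))\equiv\rho(d_j)\pmod{\cI_{j+1}}.
\end{equation}
If the division stops at move $j$, then $[d_j]_j\neq 0$ is the leading form of the left hand side, and (2) holds.

If it never stops, we pass to the limit in (\ref{eCong}). We obtain $\rho(s)=\sum_i\rho(s_i)Q_i$, where $Q_i=\sum_{l\ge0}\rho(q_i(l))$. For $n=n(\tau,i)$ we have
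\[
Q_i=\rho(q_i(0))+\rho(b_n)=\rho\bigl(q_i(0)+f_n\bigr)\in A.
\]
So (1) holds.
\end{proof}

\subsection{The main theorem}

\begin{theorem}\label{tMain}
Let $C$ be a countable commutative Noetherian local ring with maximal ideal $\m$ and residue field $k$. Then $C$ is a central subring of a ring $A$ with the following properties.
\begin{enumerate}
\item[\rm(a)] $A$ is generated as a ring by two elements $x_1,x_2$.
\item[\rm(b)] $A$ is left and right Noetherian.
\item[\rm(c)] $J(A)=\m A$, and $R=A/J(A)$ is a simple principal ideal domain.
\item[\rm(d)] $\bigcap_j\m^jA=0$ and $\bigoplus_j\m^jA/\m^{j+1}A\cong\gr C\otimes_kR$. In particular, $A$ is a domain if $C$ is regular.
\end{enumerate}
Moreover, given $r>1$ and $\ve\in(0,1)$, one can choose $A$ and extend $x_1,x_2$ to a system $x_1,\ldots,x_r$ so that, for all large $n$, the monomials of length at most $n$ in this system span a $k$-subspace of dimension at least $(r-\ve)^n$ in $R$.
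\end{theorem}

\begin{proof}
We take the ring $A=\rho(S)$ from Proposition \ref{pTails}.

(d) We first show that
\begin{equation}\label{eFilt}
A\cap\cI_e=\m^eA\quad\text{for all }e.
\end{equation}
Let $\rho(s)\in\cI_e$. Consider the right division problem in which $s_1,\ldots,s_m$ generate the ideal $\m^e$ of $C$ and all $e_i$ equal $e$. The whole coset $\rho(s)+\sum_i\rho(s_i)A$ lies in $\cI_e$, and $\sum_i[s_i]_eG=\bigoplus_{j\ge e}G_j$. So (2) is impossible, and $\rho(s)\in\m^eA$. This proves (\ref{eFilt}).

By (\ref{eFilt}) and (\ref{eKer}), the $\m$-adic filtration of $A$ has zero intersection, and its associated graded ring is $G$. Since $\gr C$ embeds in $G$ and $\bigcap_j\m^j=0$, the map $C\to A$ is injective. If $C$ is regular, then $G$ is a polynomial ring over $R$. In this case $G$, and hence $A$, is a domain.

(c) Let $s_1\in1+\m S$, $e_1=0$ and $s=1$. Then $[s_1]_0G=G$, so (2) is impossible and $\rho(s_1)$ has a right inverse in $A$. Hence $\m A\subset J(A)$. The ring $A/\m A=G_0=R$ is simple by Lemma \ref{lSimple}, so $\m A=J(A)$.

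(b) Let $I$ be a nonzero right ideal of $A$. The leading forms of its nonzero elements span a right ideal of $G$. Since $G$ is Noetherian, this right ideal is generated by the leading forms of finitely many elements of $I$. By (\ref{eFilt}), these elements can be written as $\rho(s_i)$ with $s_i\in\m^{e_i}S$, where $[s_i]_{e_i}$ is the leading form of $\rho(s_i)$. Now let $\rho(s)$ be any element of $I$. The coset in (2) is contained in $I$, so (2) is impossible. Hence $I=\sum_i\rho(s_i)A$. Left ideals are treated in the same way.

(a) We have $\rho(f_n)=0$ for all even $n$. By ($*$), the units of $C$ and the images of $x_3,\ldots,x_r$ belong to the group $\rho(\langle x_1,x_2\rangle)$. Every element of $C$ is a unit or a difference of two units. So $A$ is generated as a ring by the images of $x_1^{\pm1}$ and $x_2^{\pm1}$. Finally, since $t^{i+1}x_2=y_it^i$, we have
\[
f_0\,y_0^2=y_{L+1}^2\,y_L\cdots y_1\,y_0^2-1=x_1^{L+2}x_2\,x_1x_2^{L+2}\,x_1x_2-1.
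\]
Hence the inverses of $\rho(x_1)$ and $\rho(x_2)$ are monomials in $\rho(x_1)$ and $\rho(x_2)$.

The last claim is Lemma \ref{lGrowth}.
\end{proof}

\subsection{Main corollaries}

Recall that a ring is called a \emph{Jacobson ring} if each of its prime ideals is an intersection of primitive ideals. Conditions (c) and (d) below together form what is usually called the noncommutative Nullstellensatz.

\begin{corollary}\label{cNull}
For a field $\Phi$ the following conditions are equivalent.
\begin{enumerate}
\item[\rm(a)] $\Phi$ is uncountable.
\item[\rm(b)] Every finitely generated Noetherian $\Phi$-algebra has nilpotent Jacobson radical.
\item[\rm(c)] Every finitely generated Noetherian $\Phi$-algebra is a Jacobson ring.
\item[\rm(d)] The endomorphisms of simple modules over finitely generated Noetherian $\Phi$-algebras are algebraic over $\Phi$.
\end{enumerate}
\end{corollary}

\begin{proof}
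That (a) implies the other conditions is Amitsur's theorem \cite{Am}, \cite[Section 9.1]{MR}, combined with the nilpotency of nil ideals in Noetherian rings. Let $\Phi$ be countable, and apply Theorem \ref{tMain} to $C=\Phi(z)[h]_{(h)}$. We obtain a two-generated Noetherian $\Phi$-algebra $A$ which is a domain and has $J(A)=hA\ne0$. So (b) and (c) fail. The central element $z$ acts on every simple module as a transcendental endomorphism, so (d) fails as well.
\end{proof}

The choice $C=\mathbb{Z}_{(p)}$ gives an arithmetic version.

\begin{corollary}
For every prime $p$ there is a two-generated Noetherian domain of characteristic zero all of whose simple modules are annihilated by $p$.\qed
\end{corollary}

Bell \cite{Be1} proved that a finitely generated Noetherian algebra over an uncountable algebraically closed field remains Noetherian after any extension of the field. He asked whether this holds over all algebraically closed fields \cite[Question 1]{Be1}.

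\begin{corollary}\label{cBell}
For every countable field $\Phi$ there are a two-generated Noetherian $\Phi$-algebra $A$ and a field $C\supset\Phi$ such that $A\otimes_\Phi C$ is neither left nor right Noetherian.
\end{corollary}

\begin{proof}
Apply Theorem \ref{tMain} to $C=\Phi(z_1,z_2,\ldots)$. The ring $A\otimes_\Phi C$ is a free module over its central subring $C\otimes_\Phi C$. In this subring, the ideals generated by $z_i\otimes1-1\otimes z_i$, $i\le n$, form a strictly ascending chain. By freeness, so do their extensions to $A\otimes_\Phi C$.
\end{proof}

Our argument needs infinitely many relations and a large quotient ring $A/J(A)$. This leaves two questions open.

\begin{problem}
Is the Jacobson radical of a finitely presented Noetherian algebra nilpotent?
\end{problem}

\begin{problem}
Let $A$ be a finitely generated Noetherian algebra such that $A/J(A)$ is finite-dimensional. Must $A$ be finite-dimensional?
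\end{problem}

\section{Centers and Krull dimension}\label{sKrull}

This section is independent of the previous ones, and we do not keep their notation. Let $C$ be any nonzero countable commutative Noetherian ring, and let $X=\{\alpha_i,\beta_i\mid i\ge1\}$ be a set of variables. We denote by $K=C(X)$ the localization of $C[X]$ at the set of polynomials whose coefficients generate the unit ideal of $C$. The ring $K$ is countable and faithfully flat over $C$. By a theorem of Gilmer and Heinzer \cite{GH}, it is Noetherian.

\subsection{An infinite tensor product}

Let $Q_i$ be the $K$-algebra with generators $u_i,v_i$ and relations
\[
u_i^2=\alpha_i,\qquad v_i^2=\beta_i,\qquad u_iv_i+v_iu_i=1.
\]
It has basis $1,u_i,v_i,u_iv_i$. It is the Clifford algebra of a binary quadratic form whose discriminant $\Delta_i=1-4\alpha_i\beta_i$ is invertible. Over any commutative ring, such a Clifford algebra is an Azumaya algebra \cite[Chapter IV]{Kn}; over a field, it is central simple. In the spirit of K\"othe's examples \cite{Ko}, we form the tensor product $H=\bigotimes_{i\ge1}Q_i$ over $K$.

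\begin{lemma}\label{lFiber}
Let $\p$ be a prime ideal of $K$ and $\kappa$ the field of fractions of $K/\p$. Then $H_\kappa=H\otimes_K\kappa$ is a simple Artinian ring. If $C$ is a domain and $\p=0$, it is a division ring.
\end{lemma}

\begin{proof}
Since $\p$ is finitely generated, there is $m\ge0$ such that $\p$ is extended from a prime ideal of $C[\alpha_i,\beta_i\mid i\le m]$. Let $\kappa_0$ be the residue field of the latter. Then $\kappa$ is the field of rational functions over $\kappa_0$ in the remaining variables. Over $\kappa_0$, the product of the first $m$ Clifford algebras is a matrix algebra $\mathrm{Mat}_d(D)$, where $D$ is a finite-dimensional division algebra. So $H_\kappa=\mathrm{Mat}_d(D')$, where
\[
D'=D\otimes_{\kappa_0}\bigotimes_{i>m}(Q_i\otimes_K\kappa).
\]
Adjoin to $D$ mutually commuting pairs $u_i,v_i$, $i>m$, which centralize $D$ and satisfy $v_iu_i=-u_iv_i+1$. The result is a union of iterated skew polynomial rings, hence a domain, and $D'$ is its central localization. Thus $D'$ is a domain. It is locally finite-dimensional over $\kappa$, so it is a division ring. For the last claim take $m=0$.
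\end{proof}

\begin{lemma}\label{lH}
The ring $H$ is Noetherian.
\end{lemma}

\begin{proof}
Suppose that $H$ is not right Noetherian. Choose an ideal $\p$ of $K$ which is maximal among those for which $\bar H=H/\p H$ is not right Noetherian. If $\mathfrak a\mathfrak b\subset\p$ for strictly larger ideals $\mathfrak a$ and $\mathfrak b$, then $\mathfrak aH/\p H$ is a finitely generated module over $H/\mathfrak bH$. Then this module and $H/\mathfrak aH$ are both Noetherian, a contradiction. So $\p$ is prime, and $\bar H\subset H_\kappa$.

Let $I$ be a right ideal of $\bar H$. By Lemma \ref{lFiber}, $I\kappa=eH_\kappa$ for an idempotent $e$. Choose $0\ne c\in K/\p$ with $ce\in I$, and set $I_0=ce\bar H$. For $x\in I$ we have $cx=cex$. So $cI_0\subset cI\subset I_0$. The module $I_0/cI_0$ is cyclic over the right Noetherian ring $\bar H/c\bar H$. Hence $cI\cong I$ is finitely generated, contrary to the choice of $\p$. The argument on the left is the same.
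\end{proof}

\subsection{Adding a derivation}

\begin{theorem}\label{tCenter}
For every nonzero countable commutative Noetherian ring $C$ there is a Noetherian ring $A$ with the following properties.
\begin{enumerate}
\item[\rm(a)] $A$ is generated as a ring by seven elements.
\item[\rm(b)] The center of $A$ is $K=C(X)$, and $A$ is a free $K$-module.
\item[\rm(c)] The map $\mathfrak a\mapsto\mathfrak aA$ is a bijection between the ideals of $K$ and the ideals of $A$.
\item[\rm(d)] If $C$ is a domain, then so is $A$.
\end{enumerate}
\end{theorem}

\begin{proof}
Set $H_n=Q_{2n-1}\otimes Q_{2n}$, and let $e_{n,0}=1,e_{n,1},\ldots,e_{n,15}$ be its basis of monomials. Let $H_n^0$ be the subring generated by the six elements $u_i,v_i,\Delta_i^{-1}$, where $i=2n-1,2n$. Enumerate the elements of $K$. Let $\eta_{n,1},\ldots,\eta_{n,6}$ be the six generators of $H^0_{n+1}$, and let $\eta_{n,7}$ be the $n$th element of $K$. We put
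\[
z_n=\sum_{\mu=1}^7e_{n,\mu}\,\eta_{n,\mu}\in H_n\otimes H_{n+1}.
\]
Every element of $H$ commutes with almost all $z_n$. So $\delta(x)=\sum_n[z_n,x]$ is a $K$-linear derivation of $H$. We define $A=H[t;\delta]$. This ring is free over $K$. It is Noetherian by Lemma \ref{lH} and the Basis Theorem for skew polynomial rings. Claim (d) follows from Lemma \ref{lFiber}.

(a) Set $t_n=t-z_1-\cdots-z_{n-1}$. Then $t_{n+1}$ centralizes $H_n$. Writing $\eta_{n,0}=t_{n+1}$, we have $t_n=\sum_{\mu=0}^7e_{n,\mu}\eta_{n,\mu}$, where all $\eta_{n,\mu}$ centralize $H_n$.

The ring $H_n^0$ is an Azumaya algebra with basis $\{e_{n,\mu}\}$ over the subring generated by $\alpha_i,\beta_i,\Delta_i^{-1}$, $i=2n-1,2n$. Therefore its $\mu$th coordinate function has the form $x\mapsto\sum_jp_jxq_j$ with $p_j,q_j\in H_n^0$. It follows that $\sum_jp_jt_nq_j=\eta_{n,\mu}$. So a subring which contains $H_n^0$ and $t_n$ also contains $H_{n+1}^0$, $t_{n+1}$ and the $n$th element of $K$. By induction, $H_1^0$ and $t$ generate $A$.

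(b), (c) We first show that for every $\kappa$ as in Lemma \ref{lFiber} the algebra $A_\kappa=H_\kappa[t;\delta]$ is central simple over $\kappa$. The algebra $H_\kappa$ is central simple, infinite-dimensional and locally finite-dimensional. A nonzero proper ideal of $A_\kappa$ would contain a monic polynomial among its nonzero elements of least degree $d>0$. The quotient would be a free $H_\kappa$-module of rank $d$, so it would embed in the locally finite-dimensional algebra $\mathrm{Mat}_d(H_\kappa)$. This is impossible, because the quotient is finitely generated by (a) and contains $H_\kappa$. Thus $A_\kappa$ is simple. A central polynomial of positive degree would have its leading coefficient in $\kappa$ and would generate a proper ideal. So the center of $A_\kappa$ is $\kappa$.

Let $I$ be an ideal of $A$. After factoring out $(I\cap K)A$ and replacing $K$ by its quotient, we may assume that $I\cap K=0$, and we have to prove that $I=0$. Otherwise some $x\in I$ has prime annihilator $\p$ in $K$. Let $W$ be the annihilator of $\p$ in $K_\p$. Since $A$ is free over $K$, the image of $x$ in $A_\p$ is a nonzero element of $WA_\p=W\otimes_\kappa A_\kappa$. As $A_\kappa$ is central simple, every nonzero sub-bimodule of $W\otimes_\kappa A_\kappa$ meets $W\otimes1$ nontrivially. Thus $(I\cap K)_\p\ne0$, a contradiction. So every ideal of $A$ is extended from $K$, and (c) follows by freeness.

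Finally, the commutators with the seven generators define a map of free $K$-modules $A/K\to A^7$. It becomes injective after tensoring with any $\kappa$. If its kernel were nonzero, the same argument would give a nonzero element of the localized kernel in $W\otimes_\kappa(A_\kappa/\kappa)$, which is impossible. This proves (b).
\end{proof}

\begin{corollary}
Over every countable field there is a finitely generated algebra which is a Noetherian domain and has arbitrarily long chains of prime ideals. In particular, its Krull dimension is infinite.
\end{corollary}

\begin{proof}
Nagata's Noetherian domain of infinite Krull dimension \cite[Appendix, Example 1]{Na} is a localization of the polynomial ring in countably many variables over a given field. Take it for $C$. A chain of prime ideals of $C$ extends to a chain of the same length in $K$, and by Theorem \ref{tCenter}(c) to one in $A$.
\end{proof}

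\begin{problem}
Does every finitely generated Noetherian algebra over the complex numbers have finite Krull dimension?
\end{problem}

\section{Noetherian modules of maximal growth}\label{sMod}

A cyclic module $a\ar$ has \emph{maximal growth} if there is $c>0$ such that, for all $n$, the products of $a$ by the monomials of length at most $n$ span a space of dimension at least $cr^n$. A module is \emph{residually finite} if its submodules of finite codimension have zero intersection. It is asked in \cite[Subsection 4.4]{BO} whether a residually finite Noetherian module can have maximal growth. For modules no loss of $\ve$ is necessary, and a variant of the construction of highly transitive acts in \cite[Subsection 3.1]{BO} is sufficient.

\begin{proposition}
For any field $\Phi$ and any $r>1$ there is a cyclic residually finite $\ar$-module of maximal growth in which every nonzero submodule has finite codimension. In particular, this module is Noetherian.
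\end{proposition}

\begin{proof}
We construct finite sets $U_1,U_2,\ldots$ of words in $x_1,\ldots,x_r$ and a map $\theta$ on their union $U$. At step $i$, choose $n_i\ge i$ greater than the lengths of all words in $U_1\cup\cdots\cup U_{i-1}$. Let $T_i$ be the set of words of length at most $n_i$ without prefixes in this union. For every pair $s,s'\in T_i$ with $|s'|=n_i$, choose an integer $N(s,s')>n_i$. We require that these integers differ pairwise by more than $n_i$. Let $U_i$ consist of all words
\[
u=s''x_1^{N(s,s')}x_2,\qquad s''\in T_i.
\]
The word $u$ determines $s$, $s'$ and $s''$. We set $\theta(u)=s'$ if $s''=s$, and $\theta(u)=0$ otherwise. We take the integers $N(s,s')$ so large that $\sum_{u\in U_i}r^{-|u|}\le2^{-i-1}$.

Let $T$ be the set of words without prefixes in $U$; then $T=\bigcup_iT_i$. All words of $U$ end with $x_2$, so their proper prefixes lie in $T$. Let $V$ be the linear space with basis $T$. For $s\in T$ and a letter $x$, set $s\circ x=sx$ if $sx\notin U$, and $s\circ x=\theta(sx)$ otherwise. The module $V$ is generated by the empty word. The number of words of length $n$ in $T$ is at least $r^n\bigl(1-\sum_{u\in U}r^{-|u|}\bigr)\ge r^n/2$. So the growth of $V$ is maximal.

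The words of length at least $n_i$ span a submodule $V_i$, because the words of $U_j$ are shorter than $n_i$ for $j<i$, while $\theta(U_j)\subset V_i$ for $j\ge i$. The submodules $V_i$ have finite codimension and zero intersection, so $V$ is residually finite. Note that $V_i$ is generated by the words of length $n_i$ in $T$.

Let $0\ne a\in V$. The support of $a$ lies in some $T_i$. Let a word $s$ occur in $a$ with coefficient $\lambda\ne0$. Then $a\circ x_1^{N(s,s')}x_2=\lambda s'$ for every $s'\in T$ of length $n_i$. Hence the submodule generated by $a$ contains $V_i$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{Am} Amitsur, S. A., \emph{Algebras over infinite fields}, Proc. Amer. Math. Soc. \textbf{7} (1956), 35--48.
\bibitem{ASZ} Artin, M.; Small, L. W.; Zhang, J. J., \emph{Generic flatness for strongly Noetherian algebras}, J. Algebra \textbf{221} (1999), 579--610.
\bibitem{AKPR} Atkarskaya, A.; Kanel-Belov, A.; Plotkin, E.; Rips, E., \emph{Construction of a quotient ring of $\mathbb{Z}_2\mathcal{F}$ in which a binomial $1+w$ is invertible using small cancellation methods}, arXiv:1807.10070.
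\bibitem{BO} Bahturin, Y.; Olshanskii, A., \emph{Actions of maximal growth}, Proc. London Math. Soc. (3) \textbf{101} (2010), 27--72.
\bibitem{Bei} Beidar, K. I., \emph{Radicals of finitely generated algebras}, Uspekhi Mat. Nauk \textbf{36} (1981), no. 6, 203--204.
\bibitem{Be1} Bell, J. P., \emph{Noetherian algebras over algebraically closed fields}, J. Algebra \textbf{310} (2007), 148--155; arXiv:math/0606209.
\bibitem{Be2} Bell, J. P., \emph{On the importance of being primitive}, arXiv:2008.06605.
\bibitem{Br} Braun, A., \emph{The nilpotency of the radical in a finitely generated PI ring}, J. Algebra \textbf{89} (1984), 375--396.
\bibitem{Co} Cohn, P. M., \textsc{Skew Fields. Theory of General Division Rings}, Cambridge University Press, 1995.
\bibitem{Ge} Gerstenhaber, M., \emph{On the deformation of rings and algebras}, Ann. of Math. \textbf{79} (1964), 59--103.
\bibitem{GH} Gilmer, R.; Heinzer, W., \emph{The Noetherian property for quotient rings of infinite polynomial rings}, Proc. Amer. Math. Soc. \textbf{76} (1979), 1--7.
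\bibitem{Gr} Greenfeld, B., \emph{Affine Noetherian algebras, filtrations and presentations}, arXiv:2211.00935.
\bibitem{Gu} Gubarev, V., \emph{New results on nil rings}, arXiv:2610.34463.
\bibitem{Kn} Knus, M.-A., \textsc{Quadratic and Hermitian Forms over Rings}, Springer-Verlag, 1991.
\bibitem{Ko} K\"othe, G., \emph{Schiefk\"orper unendlichen Ranges \"uber dem Zentrum}, Math. Ann. \textbf{105} (1931), 15--39.
\bibitem{Le} Lewin, J., \emph{Fields of fractions for group algebras of free groups}, Trans. Amer. Math. Soc. \textbf{192} (1974), 339--346.
\bibitem{MR} McConnell, J. C.; Robson, J. C., \textsc{Noncommutative Noetherian Rings}, revised edition, American Mathematical Society, 2001.
\bibitem{Na} Nagata, M., \textsc{Local Rings}, Interscience, 1962.
\bibitem{RS} Resco, R.; Small, L. W., \emph{Affine Noetherian algebras and extensions of the base field}, Bull. London Math. Soc. \textbf{25} (1993), 549--552.
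\bibitem{Sm} Smoktunowicz, A., \emph{Some results in noncommutative ring theory}, Proceedings of the International Congress of Mathematicians (Madrid, 2006), Vol. II, 259--269.
\bibitem{SZ} Stephenson, D. R.; Zhang, J. J., \emph{Growth of graded Noetherian rings}, Proc. Amer. Math. Soc. \textbf{125} (1997), 1593--1605.
\end{thebibliography}
\end{document}
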